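\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bb}{\mathbf b}
\newcommand{\vv}{\mathbf v}
\newcommand{\zz}{\mathbf z}
\newcommand{\Zer}{\operatorname{Zer}}

\title[Lower bounds for triangulations and topological types]
{Doubly exponential lower bounds for triangulations and topological types of semi-algebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A compact subset of $\R^k$ described by $s$ polynomials of degree at most $d$ has a triangulation with $(sd)^{2^{O(k)}}$ simplices. It is a long-standing question whether a singly exponential number suffices. We answer it in the negative by proving a lower bound $(sd)^{2^{\Omega(k)}}$, valid for every simplicial complex homeomorphic to the set. We prove the same lower bound for the number of homeomorphism types in a semi-algebraic family, although the number of homotopy types is known to be singly exponential. Doubly exponential lower bounds also hold for Whitney stratifications, and for complex algebraic sets defined by quadrics. For arrangements of $n$ hypersurfaces of bounded degree in $\R^k$, a compatible triangulation may need $\Omega(n^{3^{(k-1)/3}})$ vertices, and already $\Omega(n^6)$ vertices when $k=5$.
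\end{abstract}

\maketitle

\section{Introduction}

Much of semi-algebraic topology rests on two finiteness theorems. Every compact semi-algebraic set is homeomorphic to a finite simplicial complex, and the fibers of a semi-algebraic map fall into finitely many homeomorphism types \cite{Hardt}. This paper is about the size of the numbers involved.

Say that a set has \emph{format} $(s,d)$ if it is defined by a Boolean combination of sign conditions on at most $s$ real polynomials of degree at most $d$. Let $\tau(s,d,k)$ be the least number such that every compact subset of $\R^k$ of format $(s,d)$ is homeomorphic to a simplicial complex with at most that many simplices. Let $\theta(s,d,k)$ be the largest number of homeomorphism types among the fibers over $\R^2$ of a subset of $\R^k\times\R^2$ of format $(s,d)$.

\subsection{Known bounds}

The standard proofs of both theorems eliminate one variable at a time, and they give
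\begin{equation}\label{eq:upper}
\tau(s,d,k)\le (sd)^{2^{O(k)}},\qquad \theta(s,d,k)\le (sd)^{2^{O(k)}}
\end{equation}
for $d\ge2$ (see \cite{SS,BPR,BV}). The known algorithms for Whitney stratification are also doubly exponential \cite{Rannou}.

Homotopy invariants behave much better. The sum of the Betti numbers of a set of format $(s,d)$ is at most $(sd)^{O(k)}$ \cite{GV}. Basu and Vorobjov \cite{BV} proved a singly exponential bound on the number of \emph{homotopy} types of fibers, and left the case of homeomorphism types open. Basu and Karisani \cite{BK} construct, for fixed $\ell$, a simplicial complex of singly exponential size that has the homology of the set up to dimension $\ell$. Whether a triangulation can be found with singly exponential complexity, meaning $(sd)^{k^{O(1)}}$, is one of the main open problems of algorithmic real algebraic geometry; see \cite{Bsurvey,BK}.

The only earlier lower bounds on $\tau$ and $\theta$ that we know of are singly exponential. Davenport and Heintz \cite{DH}, and later Brown and Davenport \cite{BD}, proved doubly exponential lower bounds for quantifier elimination and for cylindrical decomposition. These do not carry over to triangulations. Indeed, cylindrical decompositions can be doubly exponential for linear polynomials, whereas a compact set defined by linear polynomials has a barycentric triangulation of singly exponential size.

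We show that both bounds in \eqref{eq:upper} are optimal, apart from the constant in the top exponent.

\subsection{Combinatorial and algebraic complexity}

Following Basu \cite{B}, we treat the dependence on the number of sets separately from the dependence on the degree. Fix a closed definable set $T\subset\R^k\times\R^\ell$, and call its fibers over $\R^\ell$ \emph{$T$-sets}. In any o-minimal structure, the Betti numbers of a union of $n$ $T$-sets sum to $O(n^k)$, and there is an adapted cylindrical decomposition with $O(n^{2(2^k-1)})$ cells \cite[Theorems 2.3 and 2.5]{B}. An arrangement of $n$ such sets that moves with one real parameter takes $O(n^{k+3})$ homotopy types \cite{Btypes}.

If the cells need not fit together along their boundaries, the exponent of $n$ can be made linear in $k$. For semi-algebraic sets this is due to Chazelle, Edelsbrunner, Guibas and Sharir \cite{CEGS}. Koltun \cite{Koltun} improved their bound to $O(n^{2k-4+\varepsilon})$ for $k\ge4$. See \cite{AES} for recent work, and \cite{Anderson} for the o-minimal case. This might suggest that the exponent $2(2^k-1)$ is an artifact of cylindricity.

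Our starting point is the mechanism that produces this exponent in \cite{B}. There, projecting along one coordinate replaces a definable family by a new one whose members are indexed by \emph{pairs} of old members. The number of original sets on which a cell depends therefore doubles at each step. We force the same multiplication on every triangulation, in two steps.
\begin{enumerate}
\item We replace the variables to be eliminated by a cone over them. The projection of a set then appears in its \emph{closure}, at the apex of the cone. This costs one dimension.
\item We attach extra pieces along the given hypersurfaces, so that the hypersurfaces can be recognized from the topology of a single set.
\end{enumerate}
A triangulation need not respect any projection, but it must respect closures. It therefore contains the outcome of the whole elimination.

Several ingredients come from elsewhere. The averaging in Section~\ref{sec:arr} is a form of Fourier--Motzkin elimination. The repeated squaring of a relation in Section~\ref{sec:alg} is the device used in \cite{Heintz,DH}. Boolean algebras with a closure operator go back to McKinsey and Tarski \cite{MT}. Closure was studied as a quantifier by B\"urgisser and Cucker \cite{BC}, and Basu and Zell \cite{BZ} used joins to express a bounded number of quantifier alternations through Betti numbers. In our constructions each elimination costs only a bounded number of dimensions, so the number of eliminations can be linear in $k$.

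\subsection{Stratifications}

Our lower bounds apply to a wide class of decompositions. All spaces in this paper are separable and metrizable.

\begin{definition}
A \emph{stratification} of a space $X$ is a finite partition of $X$ into subspaces, called \emph{strata}, such that
\begin{enumerate}
\item each stratum is a connected topological manifold without boundary;
\item the closure in $X$ of each stratum is a union of strata.
\end{enumerate}
A stratum consisting of one point is a \emph{vertex}. The stratification is \emph{compatible} with a collection of subsets if each of them is a union of strata.
\end{definition}

Condition (2) is the frontier condition. We do not require the strata to be smooth or semi-algebraic.

\begin{example}
Let $K$ be a finite simplicial complex and $h:|K|\to X$ an arbitrary homeomorphism. The images of the open simplices form a stratification of $X$, with as many vertices as $K$. The same is true for finite regular cell complexes. A semi-algebraic Whitney stratification of a closed set gives another example, once its strata are split into connected components \cite{Mather}.
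\end{example}

The following example shows the first step of our construction.

\begin{example}
In $\R^5$, with coordinates $(x_1,x_2,x_3,t,u)$, consider the quadrics $t(x_j-c)=u$ and $t(x_j-c')=-u$. Off the hyperplane $t=0$ they meet in the set
\[
x_j=(c+c')/2,\qquad u=t(c'-c)/2,\qquad t\ne0 .
\]
The closure of this set meets $t=0$ in the plane $x_j=(c+c')/2$ of the $3$-space $t=u=0$. Let $c$ and $c'$ each take $n$ generic values, and let $j=1,2,3$. We obtain three families of $n^2$ parallel planes, which cross in $n^6$ points. All these points are vertices of any stratification compatible with the $6n$ quadrics and the hyperplane.
\end{example}

\section{Main results}

\subsection{Combinatorial complexity}

Let $e(k)$ be the largest product of positive integers whose sum is $k$. Thus $e(5)=6$, $e(6)=9$ and $e(7)=12$. In general $3^{(k-1)/3}\le e(k)\le 3^{k/3}$.

\begin{theorem}[Arrangements]\label{thm:arr}
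Let $k\ge2$ and $Q=e(k)$. For every $n\ge1$ there is a collection of at most $Qn+k$ real algebraic hypersurfaces in $\R^k$, of degree at most $k/2$, such that every compatible stratification of $\R^k$ has at least $n^Q$ vertices. The same holds for stratifications of the cube $[-1,1]^k$ that are compatible with the traces of the hypersurfaces on it.
\end{theorem}

For $k\ge5$ the exponent exceeds $k$, which is the exponent for the number of cells of the arrangement. For $k\ge6$ it exceeds $2k-4$. Hence the decompositions of \cite{CEGS,Koltun} cannot in general be refined to regular cell complexes of comparable size.

With two more dimensions we can drop all reference to the ambient space and to the individual members of the arrangement.

\begin{theorem}[Triangulations and topological types]\label{thm:set}
Let $k\ge2$ and $Q=e(k)$. There are a closed semi-algebraic set $T$ and a linear form $L$ on $\R^{k+2}$, both depending only on $k$, with the following property. For every $n\ge1$ there is a compact set $S\subset\R^{k+2}$, which is a union of at most $Qn+k$ $T$-sets, such that:
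\begin{enumerate}
\item every stratification of $S$, and in particular every simplicial complex homeomorphic to $S$, has at least $n^Q$ vertices;
\item the sets
\[
S_a=S\cup\{\zz\in[-1,1]^{k+2}\mid L(\zz)\ge a\},\qquad 0<a\le1,
\]
are all compact and contractible, and they have at least $n^Q$ different homeomorphism types.
\end{enumerate}
\end{theorem}

\subsection{Algebraic complexity}

The next theorem uses few polynomials and no inequalities. All topological terms refer to the Euclidean topology.

\begin{theorem}[Algebraic sets]\label{thm:alg}
Let $m\ge1$ and $d\ge2$, and put $k=19m+20$ and $D=d^{2^m}$. There are $15m+16$ polynomials in $\Z[A,X_1,\dots,X_k]$, of total degree at most $2d^2$, and at most $2$ if $d=2$, with the following properties. For $a\in\C$ let $V_a\subset\C^k$ be their common zero set at $A=a$.
\begin{enumerate}
\item The sets $V_a$ with $a=\exp(2\pi\sqrt{-1}/h)$, $1\le h\le D$, are pairwise non-homeomorphic.
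\item Let $a=(3+4\sqrt{-1})/5$. Let $X$ be $V_a$, or its intersection with the closed ball of radius $2$ about the origin, or its closure in $\C\mathrm P^k$. Then every stratification of $X$ has at least $D$ vertices.
\end{enumerate}
\end{theorem}

\begin{remark}
Take $d=2$ and separate real and imaginary parts. Part (2) gives a compact subset of $\R^{38m+40}$, defined by $O(m)$ quadratic equations and one quadratic inequality, all of whose triangulations have at least $2^{2^m}$ vertices. The construction shows that the coefficients can be taken to be integers of bounded size. Thus no algorithm can list the simplices of a triangulation in singly exponential time. Taking a sum of squares in part (1), we also see that the zero sets of real quartics in $38m+40$ variables have at least $2^{2^m}$ homeomorphism types.
\end{remark}

\subsection{Application}

Together the last two theorems show that \eqref{eq:upper} cannot be improved.

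\begin{corollary}\label{cor:main}
There are absolute constants $c>0$ and $k_0$ such that, for all $k\ge k_0$, $s\ge k$ and $d\ge2$,
\[
\tau(s,d,k)\ge(sd)^{2^{ck}}\qquad\text{and}\qquad\theta(s,d,k)\ge(sd)^{2^{ck}}.
\]
\end{corollary}

\section{Proofs of the main results}

We begin with some terminology and three lemmas.

\subsection{Some notation}

We write $\overline A$ for the closure of $A$, and $\Zer(g)$ for the zero set of a polynomial $g$. A subset of a space $X$ is \emph{derived from} a collection of subsets if it is obtained from them by finitely many unions, intersections, differences and closures.

The \emph{local dimension} of $X$ at a point is the least covering dimension of a neighborhood of that point. For semi-algebraic sets this is the usual local dimension. Let $X^{\ge j}$ be the set of points of local dimension at least $j$, so that $X^{\ge0}=X$.

\begin{definition}
The \emph{intrinsic} subsets of $X$ form the smallest collection that contains every $X^{\ge j}$ and is closed under finite unions, finite intersections, differences, closures, and passage to a connected component.
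\end{definition}

\subsection{Intrinsic sets and stratifications}

\begin{lemma}\label{lem:strata}
Fix a stratification of $X$.
\begin{enumerate}
\item Every set derived from unions of strata is a union of strata.
\item Every intrinsic set is a union of strata.
\item Every isolated point of a union of strata is a vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Unions of strata are closed under Boolean operations. They are closed under closure by the frontier condition, since there are finitely many strata. This proves (1). Strata are connected, so a connected component of a union of strata is again a union of strata. This proves (3).

For (2) it remains to show that $X^{\ge j}$ is the union $F$ of the closures of the strata of dimension at least $j$. Every neighborhood of a point of $F$ contains a topological $j$-cube, so $F\subset X^{\ge j}$. The open set $X\setminus F$ is a finite union of manifolds of dimension less than $j$, and hence a countable union of compact sets of dimension less than $j$. By the sum theorem \cite[Chapter III]{HW} its dimension is less than $j$. So it misses $X^{\ge j}$.
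\end{proof}

\subsection{Pinned points}

To tell spaces apart we need a count that is topologically invariant and local. An \emph{isotopy} of $X$ is a continuous map $X\times[0,1]\to X$, $(x,t)\mapsto h_t(x)$, such that each $h_t$ is a homeomorphism and $h_0$ is the identity.

A point $p\in X$ is \emph{mobile} if for every neighborhood $U$ of $p$ there is an isotopy with $h_1(p)\ne p$ that is the identity outside some compact subset of $U$. Otherwise $p$ is \emph{pinned}. Let $\nu(X)$ be the number of pinned points. Homeomorphic spaces have the same value of $\nu$.

\begin{lemma}\label{lem:pinned}
Let $X$ be a compact semi-algebraic set.
\begin{enumerate}
\item If $X'\subset X$ is open, a point of $X'$ is pinned in $X'$ if and only if it is pinned in $X$.
\item The number $\nu(X)$ is finite.
\item If $\{p\}$ is intrinsic in $X$, then $p$ is pinned.
\end{enumerate}
\end{lemma}

\begin{proof}
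(1) An isotopy of $X$ supported in a compact subset of $X'$ restricts to $X'$. A compactly supported isotopy of $X'$ extends to $X$ by the identity.

(2) Triangulate $X$. A point $p$ that is not a vertex has an open neighborhood homeomorphic to $\R\times Y$, where $Y$ is a locally compact metric space. Choose a $\frac12$-Lipschitz function $\psi$ on $\R\times Y$ with $\psi(p)>0$ and with compact support in a prescribed neighborhood of $p$. Then $h_t(x,y)=(x+t\psi(x,y),y)$ is an isotopy that moves $p$. So only vertices can be pinned.

(3) Call $A\subset X$ invariant if $h_t(A)=A$ for all isotopies and all $t$. The sets $X^{\ge j}$ are invariant, and invariance is preserved by Boolean operations and closure. Let $C$ be a connected component of an invariant set $A$, and let $x\in C$. Then $h_t(C)$ is a component of $A$. The path $t\mapsto h_t(x)$ stays in $A$, so $h_t(C)=C$. Hence every intrinsic set is invariant, and no isotopy moves $p$.
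\end{proof}

\subsection{Replacing a projection by a closure}

Let $\K$ be $\R$ or $\C$.

\begin{lemma}\label{lem:cone}
Let $Y$ be a space, and let $Z\subset\K^p\times Y$ be such that the projection $\pi:Z\to Y$ is proper. Let $B$ be a neighborhood of the origin in $\K^{1+p}$, and put
\[
\widehat Z=\{(t,t\vv,y)\mid t\ne0,\ (\vv,y)\in Z,\ (t,t\vv)\in B\}.
\]
Then the closure of $\widehat Z$ in $\K^{1+p}\times Y$ meets $\{t=0\}$ exactly in $\{0\}\times\pi(Z)$.
\end{lemma}

\begin{proof}
If $(\vv,y)\in Z$, then $(t,t\vv,y)\in\widehat Z$ for small $t\ne0$, and this point tends to $(0,0,y)$ as $t\to0$. Conversely, let $(t_i,t_i\vv_i,y_i)\in\widehat Z$ converge, with $t_i\to0$ and $y_i\to y$. By properness a subsequence of $(\vv_i,y_i)$ converges to some $(\vv,y)\in Z$. Along it $t_i\vv_i\to0$. So the limit is $(0,0,y)$, and $y\in\pi(Z)$.
\end{proof}

In our applications the coordinates are divided into blocks, and each block has its own scaling coordinate $t_i$. The lemma is applied to one block at a time. The blocks treated earlier are zero, and $Y$ is defined by requiring the scaling coordinates of the remaining blocks to be nonzero. To compute the closure in $\K^{1+p}\times Y$, one may therefore take the closure in the ambient space and then delete the hyperplanes on which those scaling coordinates vanish.

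\subsection{Proof of Theorem \ref{thm:arr}}\label{sec:arr}

Choose integers $q_0,\dots,q_m\ge2$ with sum $k$ and product $Q$. Then $m+1\le k/2$. Name the coordinates of $\R^k$ as $x_1,\dots,x_{q_0}$ and
\[
\bb_i=(t_i,u_{i,1},\dots,u_{i,q_i-1}),\qquad 1\le i\le m.
\]
Define the linear form $u_{i,q_i}$ by
\begin{equation}\label{eq:sumzero}
u_{i,1}+\dots+u_{i,q_i}=0 .
\end{equation}
Let $\Omega$ be either $\R^k$ or $[-1,1]^k$, and put $H_i=\Omega\cap\Zer(t_i)$.

For $0\le p\le m$, a \emph{word of level $p$} is a sequence $w=(w_0,\dots,w_p)$ of integers with $1\le w_i\le q_i$. For such a word and a real number $c$, let $G(w,c)$ be the set of points of $\Omega$ that satisfy
\[
t_1\cdots t_p\ne0,\qquad \bb_{p+1}=\dots=\bb_m=0,\qquad
x_{w_0}=c+\sum_{i=1}^p\frac{u_{i,w_i}}{t_i}.
\]
We write $wj$ for the word $w$ followed by the letter $j$.

\begin{lemma}\label{lem:step}
Let $1\le p\le m$, let $w$ be a word of level $p-1$, and let $c_1,\dots,c_{q_p}$ be real numbers with mean $c$. Then
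\[
G(w,c)=\Bigl(\,\overline{\textstyle\bigcap_{j=1}^{q_p}G(wj,c_j)}\cap H_p\Bigr)\setminus(H_1\cup\dots\cup H_{p-1}).
\]
\end{lemma}

\begin{proof}
Put $\varphi=x_{w_0}-\sum_{i=1}^{p-1}u_{i,w_i}/t_i$. The equations of the sets $G(wj,c_j)$ are
\[
\varphi=c_j+u_{p,j}/t_p,\qquad 1\le j\le q_p.
\]
By \eqref{eq:sumzero} their mean is $\varphi=c$. The system is therefore equivalent to
\[
\varphi=c,\qquad u_{p,j}=t_p(c-c_j)\quad(1\le j<q_p).
\]
Let $Y$ be the set of tuples $(x,\bb_1,\dots,\bb_{p-1})$ in the projection of $\Omega$ with $t_1\cdots t_{p-1}\ne0$. Let $B$ be the projection of $\Omega$ to the block $\bb_p$. Let $Z$ be the product of the single point $(c-c_j)_{j<q_p}$ with the closed subset $\{\varphi=c\}$ of $Y$. Then $Z\to Y$ is proper, and the intersection of the sets $G(wj,c_j)$ is $\widehat Z$. Now apply Lemma~\ref{lem:cone}.
\end{proof}

There are $Q$ words of level $m$. Number them by a bijection $\iota$ onto $\{1,\dots,Q\}$, and put
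\[
C_w=\{\,j\,n^{-\iota(w)}\mid j=0,\dots,n-1\,\}\subset[0,1).
\]
For $w$ of level $m$ and $c\in C_w$, let
\begin{equation}\label{eq:P}
P_{w,c}=(x_{w_0}-c)\prod_{i=1}^m t_i-\sum_{i=1}^m u_{i,w_i}\prod_{i'\ne i}t_{i'} .
\end{equation}
This polynomial has degree $m+1$. Our hypersurfaces are the zero sets of the $P_{w,c}$ and of $t_1,\dots,t_m$. Denote their traces on $\Omega$ by $M_1,\dots,M_r$, where $r=Qn+m$. Finally, put
\[
L=\frac{Q}{q_0}\,(x_1+\dots+x_{q_0}).
\]

\begin{proposition}\label{prop:points}
For each integer $h$ with $0\le h<n^Q$ there is a point $\zz_h\in\Omega$ such that $L(\zz_h)=h/n^Q$ and $\{\zz_h\}$ is derived from $M_1,\dots,M_r$.
\end{proposition}

\begin{proof}
Expansion in base $n$ gives numbers $c_w\in C_w$, one for each word of level $m$, whose sum is $h/n^Q$. For a word $w$ of lower level, let $c_w$ be the mean of $c_{w'}$ over all words $w'$ of level $m$ that begin with $w$.

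If $w$ has level $m$, then
\[
G(w,c_w)=(\Omega\cap\Zer(P_{w,c_w}))\setminus(H_1\cup\dots\cup H_m).
\]
By Lemma~\ref{lem:step} and downward induction on the level, every set $G(w,c_w)$ is derived from $M_1,\dots,M_r$.

The words of level $0$ are $(1),\dots,(q_0)$. The corresponding sets intersect in the single point $\zz_h$ given by $\bb_1=\dots=\bb_m=0$ and $x_j=c_{(j)}\in[0,1)$. Each $c_{(j)}$ is a mean of $Q/q_0$ of the original numbers. Hence $L(\zz_h)$ is the sum of all these numbers, which is $h/n^Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arr}]
The $n^Q$ points $\zz_h$ are distinct. By Lemma~\ref{lem:strata}(1), each is a vertex of every stratification of $\Omega$ compatible with $M_1,\dots,M_r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:set}}

Keep the notation above, with $\Omega=[-1,1]^k$, and put $M_0=\Omega$. For $0\le i\le r$ let $I_i\subset\R^2$ be the closed segment from the origin to $(1,i/r)$. Two different segments meet only at the origin. Define
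\[
S=\bigcup_{i=0}^r M_i\times I_i\subset[-1,1]^{k+2}.
\]
There are $r+1\le Qn+k$ pieces. Each has the form
\[
\{(\zz,\lambda_1,\lambda_2)\mid \zz\in\Omega,\ P(\zz)=0,\ 0\le\lambda_1\le1,\ \lambda_2=\sigma\lambda_1\},
\]
where $P$ has degree at most $m+1$ and may be zero. Taking $\sigma$ and the coefficients of $P$ as parameters defines the closed set $T$. We regard $L$ as a form on $\R^{k+2}$ that does not involve $\lambda_1,\lambda_2$.

\begin{proof}[Proof of part (1)]
For $i\ge1$ the piece $M_i\times I_i$ has dimension at most $k$. Hence $S^{\ge k+1}=\Omega\times I_0$. The complement of this set in $S$ is the disjoint union of the sets
\[
M_i\times(I_i\setminus\{0\}),\qquad 1\le i\le r.
\]
Each of them is closed in that complement, and hence also open in it. Being semi-algebraic, each is a finite union of connected components of the complement, and so it is intrinsic. Its closure meets $\Omega\times I_0$ in $M_i\times\{0\}$. Thus all the sets $M_i\times\{0\}$, $i\ge1$, are intrinsic in $S$.

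Since $\Omega\times\{0\}$ is closed in $S$, closures of its subsets may be taken in either space. Proposition~\ref{prop:points} now shows that each $\{(\zz_h,0)\}$ is intrinsic in $S$. By Lemma~\ref{lem:strata}(2), these $n^Q$ points are vertices of every stratification of $S$.
\end{proof}

\begin{proof}[Proof of part (2)]
The set $S_a$ is compact. Scaling $(\lambda_1,\lambda_2)$ to zero is a deformation retraction of $S_a$ onto $\Omega\times\{0\}$, so $S_a$ is contractible.

The maximum of $L$ on the cube is $Q\ge2$. So for $0<a\le1$ the set added to $S$ is a convex body of dimension $k+2$. As $\dim S=k+1$, this body is $S_a^{\ge k+2}$, and
\[
S_a\setminus S_a^{\ge k+2}=S\cap\{L<a\}.
\]
Consequently the number $f(a)=\nu(S\cap\{L<a\})$ depends only on the homeomorphism type of $S_a$.

By Lemma~\ref{lem:pinned}(1) and (2), $f(a)$ is the number of pinned points of $S$ at which $L<a$, and it is finite. By Lemma~\ref{lem:pinned}(3), $S$ has a pinned point with $L=h/n^Q$ for every $0\le h<n^Q$. Therefore
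\[
f(1/n^Q)<f(2/n^Q)<\dots<f(1),
\]
and the corresponding $n^Q$ sets $S_a$ are pairwise non-homeomorphic.
\end{proof}

\subsection{Proof of Theorem \ref{thm:alg}}\label{sec:alg}

We first derive a large finite set from $O(m)$ complex hypersurfaces. We then label these hypersurfaces by local dimension.

Fix $a\in\C\setminus\{0\}$. For $0\le j\le m$ put $D_j=d^{2^j}$ and
\[
\Gamma_j=\{(\xi,\eta)\in\C^2\mid \eta=a^i\xi^{D_j}\text{ for some integer }0\le i<D_j\}.
\]
Put $\Delta_0=\Gamma_0$, and for $0\le j<m$ put
\[
\Delta_{j+1}=\{(\xi,\eta,\zeta)\in\C^3\mid(\xi,\zeta)\in\Gamma_j,\ (\zeta,\eta)\in\Gamma_j\}.
\]
We have $a^{i'}(a^i\xi^{D_j})^{D_j}=a^{i'+iD_j}\xi^{D_{j+1}}$. It follows that for every $j$ the projection of $\Delta_j$ to the $(\xi,\eta)$-plane is $\Gamma_j$. Also, $\Delta_j$ is a finite union of graphs of polynomial maps of $\xi$. So it is closed, and its projection to the $\xi$-line is proper.

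Let $N=4m+4$. Name the coordinates of $\C^N$ as
\[
\bb_0=(t_0,x_0,y_0),\qquad \bb_j=(t_j,x_j,y_j,z_j)\quad(1\le j\le m),\qquad v.
\]
Where $t_j\ne0$, write $\xi_j=x_j/t_j$, $\eta_j=y_j/t_j$ and, for $j\ge1$, $\zeta_j=z_j/t_j$. Let $g_1,\dots,g_r$, where now $r=5m+4$, be the following polynomials in some fixed order:
\begin{gather}
t_0,\dots,t_m,\qquad g=\prod_{i=0}^{d-1}\bigl(y_0t_0^{d-1}-a^ix_0^d\bigr),\notag\\
x_jt_{j+1}-x_{j+1}t_j,\qquad y_jt_{j+1}-z_{j+1}t_j\qquad(0\le j<m),\label{eq:first}\\
x_jt_{j+1}-z_{j+1}t_j,\qquad y_jt_{j+1}-y_{j+1}t_j\qquad(0\le j<m),\label{eq:second}\\
x_m-t_m,\qquad y_m-vt_m.\label{eq:last}
\end{gather}
They are pairwise coprime. Indeed, those other than $g$ are irreducible and pairwise non-proportional. Each of them except $t_0$ involves a variable that does not occur in $g$. Finally, $t_0$ does not divide $g$, because $a\ne0$.

\begin{proposition}\label{prop:E}
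The set
\[
E_a=\{\bb_0=\dots=\bb_m=0,\ v\in\{1,a,\dots,a^{D-1}\}\}\subset\C^N
\]
is derived from $\Zer(g_1),\dots,\Zer(g_r)$, by a sequence of operations that does not depend on $a$.
\end{proposition}

\begin{proof}
For $0\le j\le m$ let $W_j$ be the set defined by
\[
\bb_0=\dots=\bb_{j-1}=0,\qquad t_j\cdots t_m\ne0,\qquad \bb_j/t_j\in\{1\}\times\Delta_j .
\]
For $F\subset\C^N$ put
\[
\Lambda_j(F)=\bigl(\overline F\cap\Zer(t_j)\bigr)\setminus\bigcup_{i>j}\Zer(t_i).
\]
We start with $W_0=\Zer(g)\setminus\bigcup_i\Zer(t_i)$.

Let $j<m$. Let $W_j'$ be the part of $W_j$ on which the two polynomials \eqref{eq:first} with index $j$ vanish. This condition says that $(\xi_j,\eta_j)=(\xi_{j+1},\zeta_{j+1})$. Let $Y$ be the set of tuples $(\bb_{j+1},\dots,\bb_m,v)$ with $t_{j+1}\cdots t_m\ne0$. Let $Z\subset\Delta_j\times Y$ be the closed subset defined by $(\xi,\eta)=(\xi_{j+1},\zeta_{j+1})$. Its projection to $Y$ is proper, because $\Delta_j$ is proper over the $\xi$-line. We have $W_j'=\widehat Z$, with $B$ the whole space of the block $\bb_j$. By Lemma~\ref{lem:cone},
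\[
\Lambda_j(W_j')=\{\bb_0=\dots=\bb_j=0,\ t_{j+1}\cdots t_m\ne0,\ (\xi_{j+1},\zeta_{j+1})\in\Gamma_j\}.
\]
Define $W_j''$ in the same way from \eqref{eq:second}. The same argument gives
\[
\Lambda_j(W_j'')=\{\bb_0=\dots=\bb_j=0,\ t_{j+1}\cdots t_m\ne0,\ (\zeta_{j+1},\eta_{j+1})\in\Gamma_j\}.
\]
Hence $W_{j+1}=\Lambda_j(W_j')\cap\Lambda_j(W_j'')$.

Finally, let $W_m'$ be the part of $W_m$ on which the polynomials \eqref{eq:last} vanish, that is, on which $(\xi_m,\eta_m)=(1,v)$. Lemma~\ref{lem:cone}, with $Y$ the $v$-line, gives
\[
\Lambda_m(W_m')=\{\bb_0=\dots=\bb_m=0,\ (1,v)\in\Gamma_m\}=E_a.\qedhere
\]
\end{proof}

Introduce new coordinates $\lambda_0,\dots,\lambda_r$. In $\C^N\times\C^{r+1}$ put $Y_0=\C^N\times\{0\}$ and
\[
Y_i=\Zer(g_i)\times\{\lambda\mid\lambda_j=0\text{ for all }j>i\},\qquad 1\le i\le r.
\]
Each $Y_i$, $0\le i\le r$, has pure complex dimension $N+i$. Let $U_a=Y_0\cup\dots\cup Y_r$, and identify $E_a$ with $E_a\times\{0\}\subset U_a$.

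\begin{proposition}\label{prop:label}
The set $E_a$ is derived from the sets $U_a^{\ge j}$, by a sequence of operations that does not depend on $a$.
\end{proposition}

\begin{proof}
The points at which $U_a$ has local dimension exactly $2(N+i)$ form the set $Y_i\setminus\bigcup_{j>i}Y_j$. This set contains all points of $Y_i$ at which $g_{i+1}\cdots g_r\ne0$. Such points are dense in $Y_i$, because the polynomials are nonzero and pairwise coprime. Thus
\[
Y_i=\overline{U_a^{\ge2(N+i)}\setminus U_a^{\ge2(N+i)+1}},\qquad 0\le i\le r.
\]
For $i\ge1$ we have $Y_i\cap Y_0=\Zer(g_i)\times\{0\}$. Since $Y_0$ is closed in $U_a$, the claim follows from Proposition~\ref{prop:E}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
We first write down equations. Put $f_i=g_ig_{i+1}\cdots g_r$. Then $U_a$ is defined by
\[
\lambda_0f_1=0,\qquad \lambda_if_i=0\quad(1\le i\le r).
\]
This is clear at points with $\lambda=0$. At any other point, let $j\ge1$ be the least index such that $\lambda_i=0$ for all $i>j$. The equations then reduce to $f_j=0$, which says that the point lies in some $Y_i$ with $i\ge j$.

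Now add $2r$ variables $\gamma_i,\mu_i$, and use the $3r+1$ equations
\begin{gather*}
\gamma_i=g_i\quad(1\le i\le r),\qquad \mu_r=\gamma_r,\qquad \mu_i=\gamma_i\mu_{i+1}\quad(1\le i<r),\\
\lambda_0\mu_1=0,\qquad \lambda_i\mu_i=0\quad(1\le i\le r).
\end{gather*}
Regard $a$ as a variable. All these equations have degree at most $2$, except the one containing $g$, whose degree is at most $d^2+d(d-1)/2\le2d^2$. Add three more variables $\omega_1,\omega_2,\omega_3$. If $d>2$, set them equal to zero. If $d=2$, impose
\[
\omega_1=y_0t_0,\qquad \omega_2=x_0^2,\qquad \omega_3=a\omega_2,
\]
and replace $g$ by $(\omega_1-\omega_2)(\omega_1-\omega_3)$.

We now have $3r+4=15m+16$ equations of the required degrees in $N+3r+4=19m+20$ variables. For $a\ne0$ their solution set $V_a$ is the graph of a polynomial map on $U_a$, and we identify the two spaces. At the points of $E_a$, every coordinate other than $v$ is zero.

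For part (1), Proposition~\ref{prop:label} shows that every homeomorphism $V_a\to V_{a'}$ carries $E_a$ onto $E_{a'}$. If $a$ is a root of unity of order $h\le D$, then $E_a$ has exactly $h$ points. This proves (1).

For part (2), note that $a=(3+4\sqrt{-1})/5$ has modulus $1$. It is not an algebraic integer, so it is not a root of unity. Hence $E_a$ consists of $D$ points of norm $1$. Let $O$ be the intersection of $V_a$ with the open ball of radius $2$. It is open in $V_a$ and in each of the three spaces $X$. Local dimension, Boolean operations and closure all commute with restriction to an open subset. So the operations of Proposition~\ref{prop:label}, performed in $X$, produce an intrinsic set $E$ with $E\cap O=E_a$. The points of $E_a$ are isolated in $E$. By Lemma~\ref{lem:strata}, they are vertices of every stratification of $X$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:main}}

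Let $k$ be large, and let $\kappa$ denote either $\tau(s,d,k)$ or $\theta(s,d,k)$. Coordinates that a construction does not use can be set to zero by one quadratic equation.

We first treat the degree. Put $m=\lfloor(k-40)/38\rfloor$ and $d'=\max(2,\lfloor\sqrt{d/2}\rfloor)$. Then $d'\ge d^{1/5}$, and the polynomials given by Theorem~\ref{thm:alg} for $m$ and $d'$ have degree at most $d$. Separate real and imaginary parts. Counting also the ball and the unused coordinates, we need at most $30m+34\le s$ polynomials. Therefore
\begin{equation}\label{eq:d}
\kappa\ge(d')^{2^m}\ge\max\bigl(2^{2^m},\,d^{2^m/5}\bigr).
\end{equation}

Next we treat the number of polynomials. If $s<4^k$, then \eqref{eq:d} already gives $\kappa\ge s^{2^m/(2k)}$.

Suppose that $s\ge4^k$. Apply Theorem~\ref{thm:set} with $k'=\lfloor(k-2)/5\rfloor$ in place of $k$, with $Q=e(k')$, and with $n=\lceil\sqrt s\rceil$. Let $m'$ be the number of blocks $\bb_i$ in that construction. To lower the degrees, introduce new variables for
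\[
\alpha_i=t_1\cdots t_i,\qquad \beta_i=t_i\cdots t_{m'},\qquad \rho_i=\alpha_{i-1}\beta_{i+1},
\]
where empty products equal $1$, and for the products $x_j\alpha_{m'}$ and $u_{i,j}\rho_i$. There are at most $4k'$ new variables. Each is defined from earlier ones by an equation of degree at most $2$, and every polynomial \eqref{eq:P} is linear in them.

Passing to the graph of these functions embeds $S$ and the sets $S_a$ in $\R^{5k'+2}\subset\R^k$. The image of $S$, and the family of the images of the $S_a$, are described by $2Qn+O(k)$ polynomials of degree at most $2$. For large $k$ this number is at most $s$, because $Q\le2^{k/5}$ and $\sqrt s\ge2^k$. Hence $\kappa\ge n^Q\ge s^{e(k')/2}$.

In all cases $\kappa\ge\max(s,d)^{2^{c'k}}$, where $c'>0$ is an absolute constant. Since $\max(s,d)\ge\sqrt{sd}$, the corollary follows with $c=c'/2$. \qed

\section{Conclusion and open problems}

We have shown that the doubly exponential bounds in the semi-algebraic triangulation theorem and in Hardt's theorem reflect the topology of the sets themselves. No other method of triangulation can avoid them. In particular, semi-algebraic families can have far more homeomorphism types than homotopy types. Three questions remain.

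The first concerns the exponent of $n$. For stratifications compatible with $n$ hypersurfaces of bounded degree in $\R^k$, the best exponent lies between $e(k)$, which is about $3^{k/3}$, and $2^{O(k)}$. We do not know whether $e(k)$ is the true value.

The second concerns smooth sets. Our examples depend on long chains of nested singularities. Does every compact nonsingular real hypersurface of degree $d$ in $\R^k$ have a triangulation of size $d^{k^{O(1)}}$?

The third concerns homotopy. Our results do not exclude a simplicial complex of singly exponential size that is only homotopy equivalent to a given set. Nor do they exclude a singly exponential algorithm for all the Betti numbers. They do show that such an algorithm cannot proceed by listing the simplices of a triangulation of its input.

\end{document}
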